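# Link maps in codimension at least three: an exact sequence, finite generation, and ranks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Haefliger's homotopy-theoretic classification of links to link maps of spheres, for any number of components and in all dimensions, in codimension at least three. It follows that the groups of link maps are finitely generated. Their ranks are the Betti numbers of an explicit complex of 2-connected coloured graphs. For two components of odd codimensions, the group is finite unless there is an integer linking number. If one codimension is even, the ranks are unbounded.

## 1. Introduction

A *link map* $S^{p_1}\sqcup\dots\sqcup S^{p_r}\to S^m$ is a continuous map under which different components have disjoint images. Let $LM^m_{p_1,\dots,p_r}$ be the set of link maps up to homotopy through link maps. Throughout,
$$a_i=m-p_i\ge 3 .$$
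In these codimensions link concordance implies link homotopy, and componentwise connected sum makes this set an abelian group ([Me, Theorem 1.1 and Corollary 1.2]; see also [BPT]). By general position, deleting a circle component does not change the group, so we assume $p_i\ge2$.

### Previous results

For embedded links in codimension at least three, Haefliger [Ha] found an exact sequence valid in all dimensions. Crowley, Ferry and Skopenkov [CFS] used it to compute the ranks. Graph complexes for embedded string links appear in [ST].

For link maps, the known classifications hold only in ranges of dimensions.

- Habegger and Kaiser [HK] proved $LM^m_{p,q}\cong\pi^s_{p+q+1-m}$ for $2p+2q\le 3m-5$. Skopenkov [Sk] gave a short proof.
- Koschorke's exact sequence [K1] reaches somewhat further. It gives infinite groups with $2p+2q=3m-4$.
- Other ranges, including some with many components, are treated by Nezhinskii [N] and Koschorke [K2].
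- The manifold calculus approach [Mu] gives a description in a stable range [GM].

To my knowledge, neither finite generation nor the ranks were known in general, even for two components.

### New results

**Theorem A.** *Fix $a_1,\dots,a_r\ge3$ and an integer $m_0\ge\max a_i+2$. There are a simply connected space $X$ and connected spaces $Y_i$, all with finitely generated abelian homotopy groups, and maps $w_i:Y_i\to\Omega^{a_i-1}X$, with the following property. For $\max a_i+2\le m\le m_0$ and $p_i=m-a_i$, there are a group $\Pi_{m-1}$ and exact sequences*
$$0\to LM^m_{p_1,\dots,p_r}\to\Pi_{m-1}\to\bigoplus_i\pi^s_{p_i}\to0, \tag{1}$$
$$\bigoplus_i\pi_{p_i}Y_i\xrightarrow{w}\pi_{m-1}X\to\Pi_{m-1}\to\bigoplus_i\pi_{p_i-1}Y_i\xrightarrow{w}\pi_{m-2}X, \tag{2}$$
*where $w=\sum\pm w_{i*}$. In particular, every group of link maps in codimension at least three is finitely generated.*

The spaces are constructed in §§3–4 from an explicit finite sequence of principal fibrations.

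A *block* is a connected finite simple graph with at least two vertices and no cut vertex. A single edge is a block. Consider blocks whose vertices are coloured by $1,\dots,r$, with adjacent vertices of different colours. Give a vertex of colour $i$ degree $a_i$, and give an edge degree $-1$. The degree of a graph is the sum of these degrees.

Let $\mathcal B=\mathcal B(a_1,\dots,a_r)$ be the real vector space spanned by isomorphism classes of such blocks with an ordering of their vertices and edges. Reordering acts by the Koszul sign, so a graph with an odd automorphism is zero. The differential is the signed sum of all deletions of one edge, where non-blocks are set to zero.

**Theorem B.** $\ \operatorname{rank}LM^m_{p_1,\dots,p_r}=\dim H^m(\mathcal B)$. *The summand of $\mathcal B$ with $n_i$ vertices of colour $i$ can contribute only if $\sum n_i(a_i-2)\le m-3$.*

Thus each rank is given by a finite computation in linear algebra.

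For two components, put $\epsilon_a=1$ for even $a$ and $\epsilon_a=0$ for odd $a$, and let
$$R_{a,b}(t)=\sum_{\substack{k\ge3\\ k\equiv a\ (2)}}t^{2a+k(b-2)}+\sum_{k\ge4}\Big\lfloor\frac{k-1}3\Big\rfloor\, t^{3a+k(b-2)-1}.$$

**Theorem C.** *Let $a=m-p\ge3$ and $b=m-q\ge3$.*

1. *If $a$ and $b$ are odd, then $LM^m_{p,q}$ is finite unless $p+q=m-1$, in which case it has rank one.*
2. *The rank of $LM^m_{p,q}$ is at least the coefficient of $t^m$ in*
$$t^{a+b-1}+\epsilon_a\epsilon_b\,t^{2a+2b-4}+\epsilon_bR_{a,b}(t)+\epsilon_aR_{b,a}(t),$$
*with equality if $4p+4q\le7m-14$. In particular, for fixed $a,b$ not both odd, the rank is unbounded as $m\to\infty$.*

The first term occurs in the dimension of the linking number. The second agrees with Koschorke's infinite groups $LM^{4k}_{4k-4,2k+2}$, $k\ge5$, quoted in [Sk]. Further examples are that $LM^{12}_{9,8}$ has rank one, and that $LM^m_{m-3,m-3}$ is finite for all $m>5$.

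### Method

We construct a link $\mathbf U$ whose ambient space and components are highly connected, and into which maps extend along concordances. Every string link map then has a monodromy in $\mathbf U$. A simultaneous surgery on the ambient manifold and the components shows that the monodromy is a complete invariant.

The design is inspired by Le Dimet's use of localization for disc links [LD] and by the Artin representation of [HL]. The surgery terminates by a dimension count like that of Zeeman's engulfing, which is also used in [Sk]. The passage from graphs to blocks in §6 is a homological version of Mayer's cluster expansion.

## 2. Linked manifolds and surgery

A *linked manifold* $\mathbf N$ is a smooth manifold $N$ with proper, self-transverse, normally framed immersions $f_i:N_i\to N$ of codimension $a_i$, whose images are pairwise disjoint. Immersions are neat at the boundary. We use collars and round corners without comment.

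The *strata* of $\mathbf N$ are the complement $N[0]$ of the images and the manifolds $N[i,k]$, $k\ge1$. A point of $N[i,k]$ is a point with exactly $k$ preimages in $N_i$, together with an ordering of them. The other sheets of $f_i$ make $N_i$ itself a linked manifold, with strata $N[i,k+1]$, $k\ge0$.

A smooth map $g:N\to U$ transverse to the strata of $\mathbf U$ pulls back a linked structure to $N$. If this structure is $\mathbf N$, normal framings included, we call $g$ a *morphism* $\mathbf N\to\mathbf U$. It induces maps $g_i:N_i\to U_i$.

Our targets will be open subsets of the product of a finite-dimensional linked manifold with a separable Hilbert space. Transversality then concerns only the first coordinate. Smooth partitions of unity and de Rham's theorem are available for these manifolds.

A *framed manifold* is a stably parallelized one, and framings are compared up to homotopy rel boundary. A framing of $N$ induces framings of the $N_i$. A *surgery of index $j$* on $W^w$ is the result of attaching a handle $D^j\times D^{w+1-j}$ to $W\times[0,1]$ in the interior of the top. All surgeries are framed.

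Fix a framed $w$-disc $\Delta$, with $w\ge1$. A *plan* for a framed manifold $W$ is a sequence of surgeries of indices at most $w/2+1$ that turns $W$ into $\Delta$.

**Lemma 2.1.**

(a) *If $W$ is framed bordant to $\Delta$ rel boundary, then it has a plan.*

(b) *Let $W'$ be obtained from $W$ by a surgery of index $j\le(w-1)/2$. A plan for $W$ gives a plan for $W'$ with the same indices and one additional index $j+1$.*

*Proof.* First consider a surgery of index $j\le(w-1)/2$ on $\Delta$ itself. Its attaching sphere bounds an embedded disc. The obstruction to extending the normal framing lies in the stable group $\pi_{j-1}O(w+1-j)$, and it vanishes because the handle is framed. So the trace is $(\Delta\times[0,1])\,\natural\,(S^j\times D^{w+1-j})$.

The map $\pi_jO(w-j)\to\pi_jO$ is onto. We can therefore choose the product structure so that the framing of $S^j\times S^{w-j}$ extends over $D^{j+1}\times S^{w-j}$. Hence this surgery is cancelled by one of index $j+1$. It also has the same result as a surgery of index $w-j$.

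(a) Build the bordism from $\Delta$, with handles in order of increasing index. If the first has index $j\le(w-1)/2$, replace it by one of index $w-j$ and reorder. Eventually all indices are at least $w/2$. Now turn the bordism upside down.

(b) The new attaching sphere has dimension at most $(w-3)/2$, and those of the plan have dimension at most $w/2$. By general position the plan can be performed away from the new surgery. It turns $W'$ into the result of one surgery of index $j$ on $\Delta$, which we then cancel. ∎

Write $I=[-1,1]$.

**Proposition 2.2.** *Let $n>\max a_i$, and suppose that $U$ and all $U_i$ are $n$-connected. Let $g:\mathbf N\to\mathbf U$ be a morphism with $N=I^n$, such that each $N_i$ is framed bordant rel boundary to a framed disc $\Delta_i$. Then there is a morphism $\mathbf N'\to\mathbf U$, equal to $g$ near the boundary, with $N'=I^n$ and $N_i'\cong\Delta_i$ as framed manifolds rel boundary.*

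*Proof.* We use the following observation. Suppose a handle $D^j\times D^l$ maps to a linked manifold, transversely to the strata on its core and on the boundary of its core. After shrinking $D^l$, the same holds on all parallel slices. The map is then transverse on $D^j\times S^{l-1}$. The $i$th pulled-back manifold is a product $F\times D^l$, attached along $\partial F\times D^l$, with $\dim F=j-a_i$. It is therefore a union of handles of indices at most $j-a_i$.

Put $n_i=n-a_i$. We keep a plan for $N$, with goal $I^n$, and a plan for each $N_i$, with goal $\Delta_i$. The first is initially empty, and the others exist by Lemma 2.1(a). There are two moves.

*Ambient move.* Take the first handle in the plan for $N$, of index $j$. Make its attaching sphere transverse to the strata, attach the handle, and extend $g$ over it using the connectivity of $U$. By the observation, each $N_i$ changes by surgeries of indices at most
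$$j-a_i\le n/2+1-a_i\le (n_i-1)/2 .$$
Update its plan by Lemma 2.1(b). The added indices are at most $j-2$.

*Component move.* Take the first handle in the plan for $N_i$, of index $j$. Since $2(j-1)\le n_i<n$, we may assume that $f_i$ embeds its attaching sphere. We may also assume that this sphere is transverse to the strata of $N_i$.

Let $t$ be a tubular immersion into $U$ of a neighbourhood of $U_i\times0$ in $U_i\times\mathbb R^{a_i}$, inducing the normal framing. Near the attaching sphere, $g=t(\tilde g,z)$, where $z$ is a submersion cutting out the given sheet. Extend the attaching map to an embedding $S^{j-1}\times D^{n_i+1-j}\times D^{a_i}\subset N$ whose last coordinate is $z$. Attach $D^j\times D^{n_i+1-j}\times D^{a_i}$ with the product framing. By the connectivity of $U_i$, the map $\tilde g$ extends over this handle, transversely to the strata of $U_i$ on the core. Extend $g$ by $t(\tilde g,z)$ and shrink the handle.

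On $N_i$ this performs the planned surgery, at $z=0$. By the observation applied to $\tilde g$, the other sheets contribute disjoint surgeries of indices at most $j-a_i$. The other components do not change. The manifold $N$ undergoes one surgery of index $j\le n_i/2+1\le(n-1)/2$. Lemma 2.1(b) applies to all these side effects. It adds an index $j+1$ to the plan for $N$, and indices at most $j-2$ to the plan for $N_i$.

*Termination.* Give an index $j$ the cost $2j$ in the plan for $N$, and the cost $2j+3$ in the plan for any $N_i$. Each move removes one entry and adds finitely many entries of strictly smaller cost. The numbers of entries of each cost therefore decrease lexicographically. After finitely many moves all plans are empty. ∎

## 3. The target $\mathbf U$

Put $\nu=3m_0$.

**Proposition 3.1.** *There is a linked manifold $\mathbf U$ with the following properties.*

- **(U1)** *$U$ and all $U_i$ are $(m_0+2)$-connected.*
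- **(U2)** *Let $\mathbf N$ be compact of dimension at most $\nu$. Let $K\subset N$ be a strong deformation retract such that each $f_i^{-1}K$ is a strong deformation retract of $N_i$. Then every morphism to $\mathbf U$ defined near $K$ agrees near $K$ with a morphism $\mathbf N\to\mathbf U$.*
- **(U3)** *$X=U[0]$ and $X_i=U[i,1]$ are simply connected and have finitely generated homology in each degree.*

The proof occupies this section.

### The initial stage

We start with a finite-dimensional version of the classifying space for immersions in [KS]. It is the interior $\mathbf U^0$ of a compact linked manifold with no points of multiplicity greater than $\nu$, whose strata $U^0[0]$ and $U^0[i,k]$, $k\le\nu$, are all $\nu$-connected.

To construct it, take the disjoint union over $i$ of the manifolds $(D^{a_i})^\nu$ with their coordinate sheets, multiplied by discs to equalize dimensions. Kill homotopy groups of the strata in order of decreasing multiplicity, keeping the ambient manifold framed, as follows. After multiplying by a large disc, a sphere $S^j$ in a stratum of multiplicity $k$ can be embedded in the boundary with a neighbourhood $S^j\times D^l\times(D^{a_i})^k$. Attach $D^{j+1}\times D^l\times(D^{a_i})^k$, choosing the trivialization so that the framing extends. This attaches $(j+1)$-cells to that stratum, and otherwise changes only strata of smaller multiplicity. Finitely many attachments suffice.

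Property (U2) holds for $\mathbf U^0$, in fact for every closed $K$. Extend over the strata in order of decreasing multiplicity. The symmetric group acts freely on $N[i,k]$, so obstruction theory gives an equivariant extension $N[i,k]\to U^0[i,k]$. Thicken it by the identity in the normal coordinates $(\mathbb R^{a_i})^k$. In these coordinates, preserving the sheets and their framings is a convex condition. So the thickening can be patched to the morphism already defined.

### Two modifications

Let $\pi$ be a finitely generated abelian group. Realize an Eilenberg–Mac Lane space for $\pi$ as an open neighbourhood $O$ of $0$ in $\ell^2$. Let $\mathbb H$ be the Sobolev space $H^1_0([0,1],\ell^2)$. The open set
$$P=\{(x,h)\in O\times\mathbb H:\ tx+h(t)\in O\text{ for all }t\}$$
is the based path space. It is contractible, and $P\to O$ is a fibration.

Suppose $U$ is open in the product of $U^0$ with a Hilbert space. In both modifications below, $U'$ has the linked structure pulled back from $U$.

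*Ambient modification.* For a smooth map $c:U\to O$, put $U'=c^*P\subset U\times\mathbb H$.

*Component modification.* Let $c:U_i\to O$ be smooth. Embed $U_i^0$ in a Euclidean space, and let $\mathcal H$ be the Hilbert space of $\mathbb H$-valued polynomials of degree at most $\nu$ on that space. Such polynomials take arbitrary values at any $\nu$ distinct points. Regard them as functions on $U_i$, and put
$$U'=\{(u,\gamma)\in U\times\mathcal H:\ (c(y),\gamma(y))\in P\text{ for all }y\in f_i^{-1}(u)\}.$$
This set is open because $f_i$ is proper. The stratum $U'[i,k]$ is an affine bundle over the fibre product of the $k$ pullbacks of $P$ to $U[i,k]$. The other strata are multiplied by $\mathcal H$.

Both modifications preserve (U2). First extend the morphism to $g:\mathbf N\to\mathbf U$. Since $U'$ is open, it suffices to extend the lift continuously and then smooth it. In the ambient case this is the lifting property of $P\to O$ for the pair $(N,K)$.

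In the component case, the lifting property for $(N_i,f_i^{-1}K)$ gives $h:N_i\to\mathbb H$ with $(cg_i,h)\in P$, agreeing with the given data near $f_i^{-1}K$. We need $\gamma:N\to\mathcal H$ with
$$\gamma(f_iy)(g_iy)=h(y)\qquad(y\in N_i).$$
Local solutions exist: extend $g_i$ and $h$ off each local sheet and interpolate. The condition is affine, so a partition of unity combines these with the given solution near $K$.

### Killing homotopy groups

By the Serre spectral sequence, both modifications keep the homology of the strata finitely generated in each degree. Filtering by multiplicity and using the Thom isomorphism, with twisted coefficients where needed, gives the same for $U$ and $U_i$.

By general position, $U^0$ and the $U^0_i$ are 2-connected. Suppose inductively that $U$ is $q$-connected and all $U_i$ are $(q-1)$-connected, where $q\ge2$. Make the ambient modification for the fundamental class $U\to K(\pi_{q+1}U,q+1)$. Now $U$ is $(q+1)$-connected, and the $U_i$ are still $(q-1)$-connected.

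Next, for each $i$ in turn, make the component modification for the fundamental class $c:U_i\to K(\pi_qU_i,q)$. Consider the maps $U'\to U$ and $U_i'\to c^*P$. Each is an equivalence on the open stratum, hence an isomorphism on $\pi_1$. On the other strata, which have codimension at least three, each is a fibration with $(q-2)$-connected fibres. By the Thom isomorphism, both maps are homology isomorphisms through degree $q+1$. Thus $U'$ is $(q+1)$-connected and $U_i'$ is $q$-connected. The other $U_j$ keep their homotopy types.

Doing this for $q=2,\dots,m_0+2$ gives (U1) and (U2). General position gives $\pi_1X=\pi_1U$ and $\pi_1X_i=\pi_1U_i$, which completes (U3). ∎

## 4. Proof of Theorem A

### String link maps

Let $a=\max a_i$. For $n\ge a$, the *trivial link* $\mathbf T^n$ in $I^n$ has components
$$T_i=I^{n-a_i}\times\{(0,\dots,0,c_i)\},$$
where the $c_i\in(-1,1)$ are distinct. Thus $\mathbf T^{n+1}=I\times\mathbf T^n$.

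A *string link map* is a proper link map $\bigsqcup I^{p_i}\to I^m$ equal to $\mathbf T^m$ near the boundary. Their concordance classes rel boundary form a group under stacking in the second coordinate. Replacing one end face of $\partial\mathbf T^{m+1}$ by a string link map gives a spherical link map. By [Me] this defines a homomorphism to $LM^m_{p_1,\dots,p_r}$.

This homomorphism is an isomorphism. It is onto because we can remove from $S^m$ a neighbourhood of a tree meeting each component of a generic link map in one simple point. It is injective because a null-homotopic link map in $\partial I^{m+1}$ bounds disjoint singular discs, and these form a concordance to $\mathbf T^m$.

We use the relative $C^0$-dense form of Hirsch's theorem [Hir]: in positive codimension, a map covered by a monomorphism of tangent bundles can be approximated by an immersion whose differential is homotopic to that monomorphism. It shows that every class is represented by an *admissible* linked cube $\mathbf L$. This means that $\mathbf L=\mathbf T^m$ near the boundary and $L_i\cong T_i$ as framed manifolds rel boundary.

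Similarly, concordant admissible cubes are joined by a linked structure on $I\times I^m$ with components $I\times I^{p_i}$. Indeed, the obstruction to extending the bundle data lies in the stable group $\pi_{p_i}O(m+1)$. It is the difference of the two framings, which is zero.

### The homomorphisms in (1)

Choose a morphism $b:\mathbf T^a\to\mathbf U$. One exists by (U2), applied to a tree meeting each $T_i$ in one leaf: map neighbourhoods of the leaves to normal discs of the $X_i$, and join these by paths in $X$. Write $b$ also for its pullback to $\mathbf T^n$.

Let $\mathcal P$ be the space of morphisms $\mathbf T^a\to\mathbf U$ equal to $b$ near the boundary, and put $\Pi_n=\pi_{n-a}(\mathcal P,b)$. Its elements are homotopy classes of morphisms $\mathbf T^n\to\mathbf U$ equal to $b$ near the boundary.

Let $K$ be the union of all faces of $I^m$ except the top face $\{1\}\times I^{m-1}$. For admissible $\mathbf L$, property (U2) extends $b$ from a neighbourhood of $K$ to $\mathbf L$. Let
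$$\lambda(\mathbf L)\in\Pi_{m-1}$$
be the restriction of the extension to the top face. Applying (U2) to a concordance, with the subset $\partial I\times I^m\cup I\times K$, shows that $\lambda(\mathbf L)$ depends only on the concordance class. Stacking shows that $\lambda$ is a homomorphism.

Given $[g]\in\Pi_{m-1}$, map $\partial I^m$ to $U$ by $g$ on the top face and by $b$ on $K$. By (U1) this extends to a transverse map of $I^m$, which gives a linked cube $\mathbf N$. Put
$$\omega[g]=\big([N_i\cup -T_i]\big)_i\in\bigoplus_i\pi^s_{p_i}.$$
By (U1) and transversality, $\omega$ is a well-defined homomorphism. Clearly $\omega\lambda=0$, and Proposition 2.2 gives $\ker\omega\subset\operatorname{im}\lambda$.

**Lemma 4.1.** *Let $\mathbf N\to\mathbf U$ be a morphism from a linked $n$-cube, with $a<n\le m_0+1$. By changing the map near one boundary point away from the link, we can add to $N_i$ a closed manifold in any given framed bordism class.*

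*Proof.* Put $d=n-a_i$ and $k=d+2$. By Freudenthal's theorem the class is represented by a map $S^{d+k-1}\to S^{k-1}$. Let $\Psi:D^{d+k}\to D^k$ be its cone. By Hirsch's theorem, approximate
$$(0,\Psi):D^{d+k}\to D^n\times D^k$$
by a neat, self-transverse, normally framed immersion. This gives a linked disc $\mathbf Z$ of dimension at most $\nu$. Its $i$th component is a disc, and its other components are empty.

Apply (U2) to a small ball around a simple point of the immersion. We obtain a morphism $\mathbf Z\to\mathbf U$. A generic slice $D^n\times\{y\}$ is a linked ball whose $i$th component is closed and represents the given class, up to a sign that we may choose. Take its boundary connected sum with $\mathbf N$, extending the morphism by a path in $X$. ∎

Applying the lemma on the top face shows that $\omega$ is onto.

Suppose $\lambda(\mathbf L)=0$. Then there is a morphism $\mathbf L\to\mathbf U$ equal to $b$ near the whole boundary. Use it on one end face of $I^{m+1}$ and use $b$ on the other faces. Extend transversely over $I^{m+1}$ by (U1). This gives a linked cube $\mathbf N$ between $\mathbf L$ and $\mathbf T^m$.

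Since $\mathbf L$ is admissible, each $\partial N_i$ bounds a framed disc. By Lemma 4.1 we may assume that $N_i$ is framed bordant to this disc, without changing the link on the boundary. Proposition 2.2 now gives a concordance from $\mathbf L$ to $\mathbf T^m$. Thus $\lambda$ is injective, and (1) is exact.

### The sequence (2)

Let $\mu_i:X_i\times S^{a_i-1}\to X$ be the boundary of a framed tubular neighbourhood of $X_i$. Let $Y_i$ be the homotopy fibre of $\mu_i(-,*):X_i\to X$. A point of $Y_i$ determines a meridian sphere with a path to the base point. This defines
$$w_i:Y_i\to\Omega^{a_i-1}X.$$
By (U3), the spaces $X$ and $Y_i$ have the properties stated in Theorem A.

By uniqueness of tubular neighbourhoods, we may replace $\mathcal P$ by the space of the following data, all fixed on $\partial I^a$: maps $T_i\to X_i$, and a map from the exterior of the tubes to $X$ that is given by the $\mu_i$ on their boundaries.

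Join each tube to the face $x_{a-1}=-1$ by a strip $T_i\times[0,1]$ in the hyperplane $x_a=c_i$. The exterior is obtained from its boundary by attaching these disjoint strips and one $a$-cell. Restriction to the tubes and strips gives a fibration
$$\Omega^aX\to\mathcal P\to\prod_i\Omega^{a-a_i}Y_i .$$

Its connecting map is the obstruction to extending over the last cell. A class $y\in\pi_*Y_i$ changes the map on the $i$th tube boundary, cut along the strip, by the difference class $w_{i*}y$. The boundary of the last cell covers this cut tube once. So the connecting map is $\sum\pm w_{i*}$, and the homotopy sequence of the fibration is (2).

By (2), the group $\Pi_{m-1}$ is polycyclic, so its subgroups are finitely generated. This proves Theorem A. ∎

## 5. A de Rham model

All algebra is over $\mathbb R$, with the Koszul sign rule. We write $SW$ for the free graded-commutative algebra on $W$, and cdga for a commutative differential graded algebra. The shift $W[-a]$ raises degrees by $a$.

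A *link algebra* $\mathcal A$ consists of cdgas $A,A_1,\dots,A_r$, homomorphisms $f_i^*:A\to A_i$, and $A$-linear chain maps $f_{i*}:A_i[-a_i]\to A$, such that
$$f_j^*f_{i*}=0\qquad(i\ne j).$$
This relation implies $f_{i*}x\cdot f_{j*}y=0$ for $i\neq j$. Hence the free link algebra on generators $V\subset A$ and $V_i\subset A_i$ is
$$A=SV\otimes\Big(\mathbb R\oplus\bigoplus_iS^{\ge1}M_i\Big),\qquad A_i=SV\otimes SV_i\otimes SM_i,\qquad M_i=f_{i*}(SV_i)\cong (SV_i)[-a_i].$$

A *cell algebra* is obtained by successively adjoining free generators, each with differential a cocycle in the preceding algebra. Let $\mathbf k$ be the link algebra with $A=A_i=\mathbb R$ and $f_{i*}=0$. A *resolution* is a quasi-isomorphism from a cell algebra to $\mathbf k$. For a resolution, put
$$\operatorname{Lin}\mathcal A=V\oplus\bigoplus_if_{i*}V_i .$$
This is the quotient complex of $A$ obtained by discarding all other monomials.

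**Lemma 5.1.** *The cohomology $H^*(\operatorname{Lin}\mathcal A)$ does not depend on the resolution.*

*Proof.* Link algebras are the algebras over a coloured operad. In characteristic zero such algebras form a model category, with quasi-isomorphisms as weak equivalences and surjections as fibrations, and cell algebras are cofibrant [Hin].

On algebras over $\mathbf k$, the functor $\operatorname{Lin}$ is left adjoint to the functor sending a complex $C$ to the square-zero extension $(\mathbb R\oplus C;\ \mathbb R\oplus C[a_i])$, where $f_i^*C=0$ and $f_{i*}$ is the identity on $C$. This right adjoint preserves surjections and quasi-isomorphisms. So $\operatorname{Lin}$ preserves weak equivalences between cofibrant objects. ∎

**Proposition 5.2.** *For any resolution $\mathcal A$,*
$$\operatorname{rank}LM^m_{p_1,\dots,p_r}=\dim H^{m-1}(\operatorname{Lin}\mathcal A).$$

*Proof.* By Lemma 5.1 it suffices to treat one resolution, which we build alongside $\mathbf U$. A *$\nu$-equivalence* is a chain map that is bijective on $H^{\le\nu}$ and injective on $H^{\nu+1}$.

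**Step 1: forms.** Choose compatible tubular immersions $U^0_i\times\mathbb R^{a_i}\to U^0$, by the usual downward induction on multiplicity (cf. [KS]). Tubes of different colours are disjoint. Each $k$-fold overlap is a product with $(\mathbb R^{a_i})^k$, whose factors are the fibres of the $k$ tubes.

Choose a smooth radial self-map of $\mathbb R^{a_i}$ that collapses the unit disc to $0$, maps its complement diffeomorphically onto $\mathbb R^{a_i}\setminus0$, and is the identity outside radius $2$. Applying these maps in all tube coordinates defines $\kappa:U^0\to U^0$.

For any stage $\mathbf U$ of §3, put
$$\hat U=(\kappa\times\mathrm{id})^{-1}U,\qquad \hat U_i=\hat U\times_UU_i .$$
The maps $\hat U\to U$ and $\hat U_i\to U_i$ are weak equivalences by [Mc, Theorem 6], since there is a basis of small product neighbourhoods with contractible preimages. The $\hat U_i$ are the closed unit tubes. The part of $\hat U$ over the stratum $U[i,k]$ is $U[i,k]\times(D^{a_i})^k$.

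On $D^{a_i}$ choose a top-degree form $\tau$ of integral one, supported in the interior, and a primitive $\sigma$. The forms $1,\sigma,\tau$ span a cdga $\Lambda$ with cohomology $\mathbb R$, in which $\sigma^2=\sigma\tau=\tau^2=0$. Define $f_{i*}y$ to be the sum of $\tau\wedge y$ over the tubes through a point. This makes the de Rham algebras
$$\Omega(\mathbf U)=(\Omega(\hat U);\Omega(\hat U_i))$$
a link algebra.

**Step 2: models of strata.** Let $\mathcal A$ be a cell algebra on finitely many generators of positive degree. Define cdgas
$$C_0=SV,\qquad C_{i,k}=SV\otimes(SV_i\otimes\Lambda)^{\otimes k}.$$
Their differentials come from that of $\mathcal A$ by substitution. In $C_0$, every $f_{j*}y$ is replaced by $0$. In $C_{i,k}$, we replace $f_{i*}y$ by $\sum_{s=1}^k\tau_sy_s$, where $s$ indexes the tensor factors, and $f_{j*}y$ by $0$ for $j\ne i$.

A map $\rho:\mathcal A\to\Omega(\mathbf U)$ induces cdga maps
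$$C_0\to\Omega(U[0]),\qquad C_{i,k}\to\Omega\big(U[i,k]\times(D^{a_i})^k\big).$$
Call $\rho$ *good* if these are $\nu$-equivalences for all $k\le\nu$.

We claim that if $\rho$ is good, then $A\to\Omega(\hat U)$ and $A_i\to\Omega(\hat U_i)$ are $\nu$-equivalences.

Let $J\subset A$ be the ideal generated by the $M_i$. Let $O_k\subset\hat U$ be the open set of points lying in at most $k$ closed tubes. Since $\tau^2=0$, the forms in $\rho(J^k)$ vanish on $O_{k-1}$. For $k\ge1$, the substitution gives an isomorphism
$$J^k/J^{k+1}\cong\bigoplus_i(\tau_1\cdots\tau_k\,C_{i,k})^{\Sigma_k}.$$
Multiplication by $\tau_1\cdots\tau_k$ is a quasi-isomorphism from $C_{i,k}$ onto its image, up to shift, because it amounts to replacing each $\Lambda$ by $\mathbb R$. On forms, the same multiplication gives the Thom isomorphism. Thus $J^k/J^{k+1}$ maps by a $\nu$-equivalence to the relative de Rham complex of $(O_k,O_{k-1})$. Induction on $k$ proves the claim for $A$, since $O_\nu=\hat U$ and $J^{\nu+1}$ lies in degrees above $3\nu$.

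For $A_i$, apply the same argument to $A_i\otimes\Lambda$, with the ideal generated by the elements $f_i^*f_{i*}y-\tau y$, $y\in SV_i$. This ideal is the kernel of $A_i\otimes\Lambda\to C_{i,1}$, and its generators map to sums over the *other* tubes. Its $k$th graded piece is $(\tau_1\cdots\tau_kC_{i,k+1})^{\Sigma_k}$. This proves the claim.

**Step 3: following the modifications.** The cell algebra with no generators has a good map to $\Omega(\mathbf U^0)$.

Suppose $\rho$ is good, and consider the next modification, given by a map $c$ from $U$ or $U_i$ to an Eilenberg–Mac Lane space. Choose closed forms $\iota$ representing a basis of its real fundamental classes. By the claim, each $c^*\iota$ is cohomologous to $\rho(z)$ for a cocycle $z$ in $A$ or $A_i$. Adjoin a generator $v$ with $dv=z$. Send $v$ to the pullback of a primitive of $\iota$ on $P$, plus a primitive of $\rho(z)-c^*\iota$.

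The Hirsch lemma [GrM] states that the forms on a principal $K(\pi,n)$-fibration, with $\pi$ finitely generated, are modelled by adjoining such transgressing generators to the forms on the base. Such extensions preserve $\nu$-equivalences. An ambient modification adds one copy of the fibration to each stratum, and one copy of the generators to its model. A component modification adds $k$ copies of each to $U[i,k]$ and $C_{i,k}$. Hence the extended map is good.

At the final stage, the claim and §3 show that $A$ is cohomologically $(m_0+3)$-connected and that the $A_i$ are cohomologically $(m_0+2)$-connected. Continue algebraically for $q\ge m_0+3$. First kill a basis of $H^{q+1}(A)$ by generators of degree $q$. Then kill bases of the $H^q(A_i)$ by generators of degree $q-1$. The new elements of $M_i$ have degree at least $q+2$, so the connectivities increase as in §3. The union is a resolution, and these additional generators do not affect the degrees used below.

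**Step 4: the map $w$.** In $C_{i,1}$ write
$$dx=\bar dx+\tau\,\theta(x),\qquad x\in \bar C=S(V\oplus V_i),$$
where $\theta$ is a derivation. The equation $d^2=0$ shows that $s(x)=x-\sigma\theta(x)$ defines a cdga map $s:(\bar C,\bar d)\to C_{i,1}$. It is a section of the quasi-isomorphism $C_{i,1}\to\bar C$. So, in our range, $SV$ is a Sullivan model of $X$ and $\bar C$ is one of $X_i$.

On $X_i\times S^{a_i-1}$ we have $\tau=0$, and $\sigma$ represents the generator of the sphere. For $v\in V$ we have $v=s(v)+\sigma s(\theta v)$. Thus $\mu_i$ is modelled by
$$v\mapsto v+\sigma\,\theta(v).$$

We now use the standard properties of Sullivan models [FHT, §15]. The map $X_i\to X$ is modelled by the inclusion $SV\subset\bar C$, so its homotopy fibre $Y_i$ is modelled by $SV_i$. The real homotopy groups of $X$ and $Y_i$ are dual to the cohomology of $V$ and $V_i$ with their linear differentials. The adjoint $Y_i\times S^{a_i-1}\to X$ of $w_i$ is modelled by $v\mapsto\sigma\,\theta(v)|_{V=0}$. Hence $w_{i*}$ is dual, up to sign, to the linear part $V\to V_i$ of $\theta$.

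This linear part induces the connecting map of
$$0\to\bigoplus_iV_i[-a_i]\to\operatorname{Lin}\mathcal A\to V\to0 .$$
Compare the long exact sequence of this extension with (2). The groups $\pi^s_{p_i}$ are finite, so (1) gives the proposition. ∎

## 6. Proof of Theorem B

### A weighted resolution

Use weights in $\mathbb N^r$, with $f_{i*}$ adding the $i$th basis vector. Construct a resolution by induction on the total weight $n\ge1$. First adjoin generators to $V$ that kill a homogeneous basis of $H(A)$ in weight $n$. Then adjoin generators to each $V_i$ that kill a homogeneous basis of $H(A_i)$ in weight $n$. The second step changes $A$ only in higher weights. Each weight is finite-dimensional.

We use the following fact, which follows by induction from the word-length filtration.

**(F)** Let $SW$ be a weight-graded cdga with generators of positive weight. If it is acyclic in weights $1,\dots,n-1$, then so is its complex of indecomposables $W$, and $H(SW)\cong H(W)$ in weight $n$.

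Define the *reduced degree* of an element of weight $(n_i)$ to be its degree minus $\sum n_i(a_i-2)$. Then $f_{i*}$ has reduced degree $2$. We claim that
$$V\text{ lies in reduced degrees}\ge1,\qquad V_i\text{ lies in reduced degrees}\ge0. \tag{3}$$
Assume this below weight $n$. Before the new generators are adjoined, the weight $n$ part of $A$ lies in reduced degrees at least $2$. This gives the bound for $V$. By (F), the cohomology of $A_i$ that is then killed is that of $V\oplus M_i$ in weight $n$. It lies in reduced degrees at least $1$, which gives the bound for $V_i$.

### Resolving disjointness by edges

Let $G$ be the tensor product of $SV$ with the span of all properly coloured finite simple graphs, possibly empty or disconnected, whose vertices of colour $i$ carry labels in $SV_i$. Graphs are multilinear in their labels. Degrees and signs are as in $\mathcal B$, with the labels included, and a vertex of colour $i$ has the weight of $f_{i*}$.

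Define $G_i$ in the same way, but with a distinguished *root* of colour $i$. The root contributes only the degree and weight of its label. Multiplication is disjoint union in $G$, and union along the root in $G_i$.

There are surjections $G\to A$ and $G_i\to A_i$. They kill every graph that has two different colours, and send a non-root vertex of colour $i$ labelled $y$ to $f_{i*}y$.

Let $\delta$ be the signed sum of all edge deletions. On a fixed vertex set, the graphs form the exterior algebra on the permitted edges. This is $\delta$-acyclic unless there are no permitted edges. Hence both surjections are quasi-isomorphisms for $\delta$, if the targets are given zero differential.

We lift the differential of $\mathcal A$ to $d=\delta+\partial$. The operator $\partial$ replaces an occurrence of a generator $v$ by an element $\xi(v)$, and sums over occurrences. For $v\in V$ we take $\xi(v)\in G$. For $v\in V_i$ we take $\xi(v)\in G_i$ and glue its root to the vertex carrying $v$. The operator $d^2$ substitutes $d\xi(v)$ for $v$, so it vanishes if all $\xi(v)$ are cocycles.

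Choose the $\xi(v)$ in the order in which the generators were adjoined. At each stage $\partial$ replaces a generator by earlier ones. Filter each weight lexicographically by the numbers of occurrences of the generators, latest first. The associated graded differential is $\delta$, so the surjections remain quasi-isomorphisms. We can therefore choose the next $\xi(v)$ to be a cocycle lifting $dv$. In the end, $G$ and $G_i$ are acyclic in positive weights.

Both $G$ and $G_i$ are free graded-commutative algebras. The indecomposables of $G$ are
$$Q=V\oplus\langle\text{connected labelled graphs}\rangle .$$
Those of $G_i$ contain $Q$ as a subcomplex. The quotient $Q_i$ is spanned by $V_i$ and by the connected rooted graphs with root label $1$ that remain nonempty and connected when the root is deleted. By (F), the complexes $Q$ and $Q_i$ are acyclic.

### Reduction to blocks

The *pieces* of a connected graph with monomial labels are its maximal blocks and the individual $V_i$-factors of its labels. Each such factor is regarded as a piece with one vertex.

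On graphs in $Q$ or $Q_i$, the differential never decreases the number of pieces. Deleting a bridge gives zero. Deleting any other edge leaves at least one block in place of the original block. Each surviving term of $\xi(v)$ is a connected rooted graph of positive weight, so it has at least one piece.

Let $Q'\subset Q$ and $Q_i'\subset Q_i$ be the subcomplexes spanned by graphs with at least two pieces. Put $E_i=Q_i/Q_i'$. There is an exact sequence
$$0\to\mathcal B_i\to E_i\to V_i\to0, \tag{4}$$
where $\mathcal B_i$ is the complex of blocks with a root of colour $i$.

**Lemma 6.1.** *The complexes $E_i$ and $Q'$ are acyclic.*

*Proof.* Filter $Q'$ and $Q_i'$ by the number of pieces. The associated graded differential acts on each piece separately.

Call a piece a *leaf* if it shares exactly one vertex with the other pieces. In $Q_i'$, do not count the piece containing the root as a leaf. The pieces are arranged in a tree, so every graph under consideration has a leaf.

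Fix the vertex sets and incidences of the non-leaf pieces, and the attaching vertices of the leaves. The graded differential preserves these data. A leaf attached at a vertex of colour $j$ ranges over the complex $E_j$. Hence the associated graded complex is a direct sum of complexes
$$(C\otimes E_{j_1}\otimes\dots\otimes E_{j_s})_\Gamma,\qquad s\ge1,$$
where $C$ accounts for the rest of the graph and $\Gamma$ is a finite symmetry group.

In $Q'_i$ the root piece has positive weight, so each leaf has smaller weight than the whole graph. Suppose all $E_j$ are acyclic below total weight $n$. Then $Q_i'$ is acyclic in weight $n$, and so is $E_i=Q_i/Q_i'$. By induction all $E_i$ are acyclic. The displayed decomposition then shows that $Q'$ is acyclic. ∎

Consequently $Q/Q'$ is acyclic. It is spanned by $V$, by single vertices labelled by $1$ or by an element of $V_i$, and by blocks with all labels $1$. This gives an exact sequence of complexes
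$$0\to\mathcal B\oplus\bigoplus_i\mathbb R[-a_i]\to Q/Q'\to\operatorname{Lin}\mathcal A\to0 .$$
Since $m>a_i$, we obtain $H^{m-1}(\operatorname{Lin}\mathcal A)\cong H^m(\mathcal B)$. Proposition 5.2 now gives the rank formula.

By (3), (4) and Lemma 6.1, $H(\mathcal B_i)$ lies in reduced degrees at least $1$. Summing over the choices of a root and then forgetting the root multiplies a block by its number of vertices. So $\mathcal B$ is a retract of $\bigoplus\mathcal B_i[-a_i]$, and $H(\mathcal B)$ lies in reduced degrees at least $3$. In degree $m$ this is the inequality $\sum n_i(a_i-2)\le m-3$. ∎

## 7. Proof of Theorem C

### Part 1

Let $a$ and $b$ be odd. Write $[x]=f_{1*}x$ and $\langle y\rangle=f_{2*}y$. Take
$$V=\operatorname{span}(\alpha,\beta,\gamma),\qquad V_1=\mathbb Ru,\qquad V_2=\mathbb Rv,$$
with
$$d\alpha=[1],\quad d\beta=\langle1\rangle,\quad du=f_1^*\beta,\quad dv=f_2^*\alpha,\quad d\gamma=\alpha\beta+[u]+\langle v\rangle .$$
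Here $\alpha,\beta$ are even and $u,v,\gamma$ are odd. We have $d[u]=-\beta[1]$ and $d\langle v\rangle=-\alpha\langle1\rangle$, so $d^2\gamma=0$. Since $u^2=v^2=0$, the space $M_1$ is spanned by $[1],[u]$, and $M_2$ by $\langle1\rangle,\langle v\rangle$.

We check that this is a resolution. The algebra $A_1$ is free on $\alpha,\beta,\gamma,u,[1],[u]$. Its linear differential is
$$\alpha\mapsto[1],\qquad u\mapsto\beta,\qquad\gamma\mapsto[u],$$
which is acyclic. So $H(A_1)=\mathbb R$, and likewise $H(A_2)=\mathbb R$.

The algebra $A$ is the fibre product of $A/(M_2)$ and $A/(M_1)$ over $S(\alpha,\beta,\gamma)$. These three algebras have cohomology $\mathbb R[\beta]$, $\mathbb R[\alpha]$ and $\mathbb R[\alpha,\beta]/(\alpha\beta)$, respectively. The Mayer–Vietoris sequence gives $H(A)=\mathbb R$.

The complex $\operatorname{Lin}\mathcal A$ has basis $\alpha,\beta,\gamma,[u],\langle v\rangle$. Its only nonzero differential is $\gamma\mapsto[u]+\langle v\rangle$. So its cohomology has three basis classes, in degrees $a-1$, $b-1$ and $a+b-2$. Since $m>\max(a,b)$, Proposition 5.2 gives rank one if $m=a+b-1$, and rank zero otherwise. In the latter case the group is finite by Theorem A.

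### Part 2

We compute the summands of $\mathcal B$ with $j\le3$ vertices of colour 1 and $k\ge j$ vertices of colour 2.

*The case $j=1$.* The only block is the edge, of degree $a+b-1$.

*The case $j=2$.* The only block is the complete bipartite graph $K_{2,k}$, of degree $2a+k(b-2)$. Transpositions of vertices of colours 2 and 1 act by $(-1)^b$ and $(-1)^{a+k}$, respectively. So this graph contributes exactly when $b$ and $a+k$ are even.

*The case $j=3$.* Number the three vertices of colour 1; we take $\Sigma_3$-coinvariants at the end. A vertex of colour 2 is joined either to two of them or to all three. This gives three types $x,y,z$ of degree $b-2$, and one type $s$ of degree $b-3$.

A graph is a monomial of length $k$ in $S(x,y,z,s)$, and we choose signs so that $ds=x+y+z$. A transposition acts by permuting $x,y,z$ and multiplying by $(-1)^{a+k}$. A monomial fails to be a block in exactly two cases:

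- it has no factor $s$ and involves at most two of $x,y,z$;
- it has one factor $s$ and involves at most one of $x,y,z$.

If $b$ is odd, then $x,y,z$ are odd, and every nonzero monomial of length $k\ge3$ is a block. The cohomology of $S(x,y,z,s)$ is an exterior algebra on two generators. It vanishes in length $k\ge3$, so there is no contribution.

If $b$ is even, then $s^2=0$ and the complex is $sF\to F'$. Here $F$ is spanned by the monomials of length $k-1$ in $x,y,z$ that involve at least two letters, and $F'$ by those of length $k$ that are divisible by $xyz$. The map multiplies by $x+y+z$ and discards monomials not divisible by $xyz$. It is onto, because $\mathbb R[x,y,z]/(x+y+z)$ is spanned by monomials in $x,y$, and pure powers would map to zero.

Put $\Theta=(1-t)(1-t^2)(1-t^3)$. The multiplicities in the kernel of the trivial and sign representations, for the permutation action, have generating functions in $k$ equal to
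$$\frac t\Theta-\frac t{1-t}-\frac{t^3}\Theta\qquad\text{and}\qquad\frac{t^4}\Theta-\frac{t^6}\Theta .$$
Both equal $t^4/\big((1-t)(1-t^3)\big)$. So for either parity of $a+k$, the cohomology has dimension $\lfloor(k-1)/3\rfloor$. It lies in degree $3a+k(b-2)-1$.

Adding the summands with the colours exchanged gives the stated series as a lower bound. Every remaining summand has at least four vertices of each colour. By Theorem B it can contribute only if $m\ge4a+4b-13$, that is, only if $4p+4q\ge7m-13$. ∎
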